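\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
{\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}}

\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Rbb}{{\mathbb{R}}}
\newcommand{\Zbb}{{\mathbb{Z}}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\adj}{adj}
\newcommand{\qede}{\hfill$\lrcorner$}

\title{Cremona transformations with prescribed multidegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, log-concavity is asymptotically the only restriction on the multidegrees of a Cremona transformation. A sequence of positive integers $(1,d_1,\dots,d_{n-1},1)$ occurs as soon as $m=\min(d_1,d_{n-1})$ is large and $d_i^2\ge(1+m^{-\eta})d_{i-1}d_{i+1}$ for all $i$, where $\eta>0$ depends only on $n$. In particular, almost all log-concave sequences occur. The same criterion holds for dominant rational maps of any degree. We also show that for $n\ge4$ a margin of this form cannot be avoided.
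\end{abstract}

\maketitle

%%%

\section{Introduction}\label{intro}

\subsection{}
Let $\varphi:\Pbb^n\dashrightarrow\Pbb^n$ be a dominant rational map over an algebraically closed field of any characteristic, with graph $\Gamma\subseteq\Pbb^n\times\Pbb^n$. Writing $h$ and $H$ for the hyperplane classes of the source and the target, we obtain positive integers
\[
\gamma_i=h^{n-i}\cdot H^i\cdot\Gamma\quad,\qquad i=0,\dots,n\quad,
\]
the {\em multidegrees\/} of $\varphi$. Thus $\gamma_0=1$, $\gamma_1$ is the degree of the forms defining $\varphi$, and $\gamma_n$ is the degree of the corresponding field extension. Cremona transformations are the maps with $\gamma_n=1$, and for these $\gamma_{n-1}$ is the degree of the forms defining the inverse. By the Hodge index theorem (\cite{Laz}, \S1.6), the multidegrees are {\em log-concave:}
\[
\gamma_i^2\ge\gamma_{i-1}\gamma_{i+1}\quad.
\]
This implies the classical Cremona inequalities $\gamma_{i+j}\le\gamma_i\gamma_j$.

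The multidegrees of a given map can often be computed from polytopes. Mixed volumes do this for monomial maps (cf.~\cite{GSP}), and Aluffi's formulas \cite{Aluffi} do it for monomials in suitably transversal hypersurfaces. We are concerned with the inverse problem, raised by Dolgachev (\cite{Dolgachev}, \S7.1): {\em which log-concave sequences $(1,d_1,\dots,d_{n-1},1)$ are the multidegrees of a Cremona transformation?}

For $n=2$ they all are, by work of de Jonqui\`eres. Pan \cite{Pan2} proved that they all are for $n=3$, and Grassi and Massarenti \cite{GM} realize those with $n=4$ and $d_1=2$, in both cases in characteristic $0$. On the other hand, Huh (\cite{Huh2}, \S5) deduced from results of Pirio and Russo that $(1,2,3,4,2,1)$ does not occur. If only monomial maps are allowed, then there are gaps even among the values of $\gamma_{n-1}$ for a fixed $\gamma_1$ (Johnson, \cite{Johnson}). In arbitrary dimension, Huh (\cite{Huh1}, Theorem~21) proved that some {\em multiple\/} of a positive log-concave sequence is the class of a subvariety of $\Pbb^n\times\Pbb^n$. This does not yield rational maps, since passing to a multiple destroys the conditions $d_0=1$ and $d_n=1$.

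Our main result solves the problem in all dimensions, outside a thin layer along the boundary of the log-concave region.

\begin{theorem}\label{main}
For every $n\ge3$ there exist $\eta>0$ and $m_0$ with the following property. Let $d_0=1,d_1,\dots,d_n$ be positive integers such that $m:=\min(d_1,d_{n-1})\ge m_0$ and
\begin{equation}\label{eq:margin}
d_i^2\ge(1+m^{-\eta})\,d_{i-1}d_{i+1}\qquad\text{for $0<i<n$}\quad.
\end{equation}
Then there is a dominant rational map $\Pbb^n\dashrightarrow\Pbb^n$ with multidegrees $(d_0,\dots,d_n)$. If $d_n=1$, this map is a Cremona transformation, and it may be defined over the prime field.
\end{theorem}

\begin{corol}\label{density}
Let $n\ge3$.
\begin{itemize}
\item[(i)] Among the log-concave sequences of positive integers $(1,d_1,\dots,d_{n-1},1)$ with $d_1=d$, the proportion of those that are the multidegrees of a Cremona transformation is $1-O(d^{-\eta})$.
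\item[(ii)] Let $c_1,\dots,c_{n-1}$ be positive integers with $c_i^2>c_{i-1}c_{i+1}$ for $1<i<n-1$. Then for all sufficiently large $k$ there is a Cremona transformation with multidegrees $(1,kc_1,\dots,kc_{n-1},1)$.
\end{itemize}
\end{corol}

Some margin is needed in~\eqref{eq:margin} as soon as $n\ge4$.

\begin{prop}\label{obstruction}
If $n\ge3$, $\gamma_1=a$, and $\gamma_2=a^2-1$, then $\gamma_3\le a^3-3a+2$. Consequently, for every $n\ge4$ there are infinitely many log-concave sequences $(1,d_1,\dots,d_{n-1},1)$ that are not multidegrees, and Theorem~\ref{main} fails for all $\eta>2$.
\end{prop}

\begin{remark}
(i) For instance, no Cremona transformation of $\Pbb^4$ has multidegrees $(1,3,8,21,1)$.

(ii) Our proof gives $\eta=10^{-5}n^{-4}$. We do not determine the best exponent, nor which sequences in the boundary layer occur.
\qede\end{remark}

\subsection{}
The Cremona transformations we construct are given by monomials in the coordinates and in one further polynomial. They belong to the class of {\em stellar\/} transformations introduced by Pan \cite{Pan1}. Let $r=n-1$, and use affine coordinates $(x,z)=(x_1,\dots,x_r,z)$ on $\Pbb^n$. For linearly independent $q_1,\dots,q_r\in\Zbb^r$ and a nonzero Laurent polynomial $F(x)$, consider
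\begin{equation}\label{eq:map}
\varphi:\quad(x,z)\mapsto\left(x^{q_1},\dots,x^{q_r},\frac{F(x)}z\right)\quad.
\end{equation}
Let $P\subseteq\Rbb^r$ be the standard simplex, let $Q=\conv(0,q_1,\dots,q_r)$, and let $N$ be the convex hull of $P+Q$ and the exponents of $F$. We normalize mixed volumes so that $\MV(P,\dots,P)=1$, and $K[j]$ stands for $j$ copies of $K$.

\begin{theorem}\label{formula}
The multidegrees of the map~\eqref{eq:map} are $\gamma_0=1$, $\gamma_n=|\det(q_1,\dots,q_r)|$, and
\[
\gamma_i=\MV(N,P[r-i],Q[i-1])\qquad\text{for $1\le i\le r$}\quad.
\]
\end{theorem}

No transversality or genericity is required of $F$.

\begin{example}
Let $\varphi(x,y,z)=(x^2y,\,xy,\,(1+x^4+y^4)/z)$. Here $N=4P$ and $\MV(P,Q)=3$, so the multidegrees are $(1,4,12,1)$. Indeed the inverse is
\[
(x,y,z)\mapsto\left(\frac xy,\ \frac{y^2}x,\ \frac{x^4y^4+x^8+y^{12}}{x^4y^4z}\right)\quad,
\]
which is defined by forms of degree $12$.
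\qede\end{example}

To prove Theorem~\ref{main} we will take $F=x^{w_0}+\cdots+x^{w_r}$, and arrange for $\gamma_i$ to be a single determinant, formed from $w_i-w_0$ and from edges of $P$ and $Q$. We first find {\em real\/} vectors for which these determinants equal the $d_i$. For this we adapt the device of rescaling a simplex along the coordinate axes, used by Shephard \cite{Shephard} and by Huh \cite{Huh1} to realize log-concave sequences by mixed volumes. The main difficulty is then to move these vectors into a lattice for which $P$ is unimodular, keeping all the determinants exactly. Rounding does not achieve this. We build the lattice one dimension at a time, with prime minors, using Weil's bound for Kloosterman sums.

Theorem~\ref{formula} is proved in \S\ref{pf1}, the lattice is constructed in \S\ref{lattices}, and Theorem~\ref{main} is proved in \S\ref{pf2}. Corollary~\ref{density} and Proposition~\ref{obstruction} are proved in \S\ref{boundary}.

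%%%

\section{Proof of Theorem~\ref{formula}}\label{pf1}

\subsection{}
The values of $\gamma_0$ and $\gamma_n$ are clear from~\eqref{eq:map}. Let $Y$ be a nonsingular projective toric variety whose fan refines the normal fans of $P$, $Q$, $N$. These polytopes determine globally generated divisors $D_P$, $D_Q$, $D_N$ on $Y$, whose intersection numbers are the corresponding mixed volumes (\cite{Fulton}, \S5.4).

The polynomial $F$ is a section of $D_N$. Since $P+Q\subseteq N$, the constant $1$ defines a section $\tau$ of $D_N-D_P-D_Q$, with no zeros on the torus. Consider the boundary divisor of $Y$ with primitive outer normal $u$. The section $F$ is not identically zero on it if $\max_Nu$ is attained at an exponent of $F$, and $\tau$ is not identically zero on it if $\max_Nu$ is attained on $P+Q$. One of these holds by the definition of $N$. Therefore no divisor of $Y$ is a common zero of $F$ and $\tau$.

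\subsection{}
Complete the total spaces of $\mathcal O(D_P)$ and $\mathcal O(D_Q)$ to $\Pbb^1$-bundles, with fiber coordinates $(s:z)$ and $(s':z')$, and let $Z$ be their fiber product over $Y$. The base-point-free systems
\[
(s:sx_1:\dots:sx_r:z)\quad,\quad(s':s'x^{q_1}:\dots:s'x^{q_r}:z')
\]
define a morphism $Z\to\Pbb^n\times\Pbb^n$. The classes $h$, $H$ pull back to the classes of $z=0$, $z'=0$. The divisors $s=0$, $s'=0$ have classes $h-D_P$, $H-D_Q$. Hence on $Z$ we have
\begin{equation}\label{eq:relations}
h^2=h\cdot D_P\quad,\quad H^2=H\cdot D_Q\quad,
\end{equation}
and $h\cdot H$ is the class of a section of $Z\to Y$.

Let $X\subseteq Z$ be the hypersurface $\tau zz'=Fss'$. Its generic fiber over $Y$ is a smooth conic, and it contains no divisor pulled back from $Y$, since $F$ and $\tau$ have no common divisor. So $X$ is integral, and it maps birationally onto the graph of $\varphi$. Its class is $h+H+D_N-D_P-D_Q$, and~\eqref{eq:relations} gives $h\cdot H\cdot X=h\cdot H\cdot D_N$. For $1\le i\le r$ we conclude that
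\[
\gamma_i=h^{n-i}\cdot H^i\cdot X=h\cdot H\cdot D_P^{r-i}\cdot D_Q^{i-1}\cdot D_N=\MV(N,P[r-i],Q[i-1])\quad,
\]
proving Theorem~\ref{formula}.

%%%

\section{Lattices with prescribed minors}\label{lattices}

\subsection{}
This section is independent of the geometry. Fix $r\ge2$, and let $\alpha=1/(400r^2)$.

\begin{prop}\label{arith}
Let $C\ge1$, and let $M$ be sufficiently large in terms of $r$ and $C$. Let $d_1,\dots,d_{r+1}$ be positive integers, $f^*$, $g^*$ real $r\times r$ matrices, and $v_0^*,\dots,v_r^*\in\Rbb^r$ row vectors, where all these integers and entries have absolute value at most $M^C$. Assume that
\begin{itemize}
\item $f^*$ is upper unitriangular, $g^*$ is lower triangular with positive diagonal, and $|g^*_{jk}|\le M^\alpha g^*_{kk}$ for all $j,k$;
\item the products $E_j^*=g^*_{11}\cdots g^*_{jj}$ (with $E_0^*=1$) satisfy $E_j^*\ge M$ for $0<j<r$, $E_r^*=d_{r+1}$, and $E^*_{i-1}v^*_{ii}=d_i$ for $1\le i\le r$;
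\item $d_1\ge M$ and $d_r\ge Md_{r+1}$.
\end{itemize}
Then there are an upper unitriangular matrix $f$, a lower triangular matrix $g$, and vectors $v_0,\dots,v_r$, such that the rows of $g$ and the $v_i$ belong to the lattice spanned by the rows of $f$,
\begin{equation}\label{eq:exact}
g_{11}\cdots g_{rr}=d_{r+1}\quad,\qquad g_{11}\cdots g_{i-1,i-1}\,v_{ii}=d_i\quad(1\le i\le r)\quad,
\end{equation}
and for all indices
\begin{equation}\label{eq:approx}
\begin{gathered}
|f_{jk}-f^*_{jk}|\le M^{-\alpha}\quad,\quad|g_{jk}-g^*_{jk}|\le M^{-\alpha}g^*_{kk}\quad,\\
|v_{ik}-v^*_{ik}|\le M^{-\alpha}(1+g^*_{kk}+v^*_{kk})\quad.
\end{gathered}
\end{equation}
\end{prop}

The proof takes up the rest of the section. It uses the following three results, where $e(t)=e^{2\pi it}$.
\begin{itemize}
\item (Huxley, \cite{Huxley}.) The number of primes in $[x,x+y]$ is asymptotic to $y/\log x$, uniformly for $x^{3/4}\le y\le x$.
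\item (Weil, \cite{Weil}.) If $E$ is prime and $a,b$ are not both $0$ mod $E$, then
\[
\Big|\sum_{s=1}^{E-1}e\big((as+b\bar s)/E\big)\Big|\le2\sqrt E\quad,
\]
where $\bar s$ is the inverse of $s$ mod $E$.
\item (Erd\H os--Tur\'an--Koksma; \cite{DT}, Theorem~1.21.) Consider a finite family of points $\omega\in(\Rbb/\Zbb)^l$. Suppose that the average of $e(k\cdot\omega)$ has absolute value at most $B$ for all nonzero $k\in\Zbb^l$ with entries in $[-R,R]$. Then the proportion of the points lying in any box differs from the volume of the box by $O_l(R^{-1}+R^lB)$.
\end{itemize}

\subsection{}
In this section, implied constants depend only on $r$ and $C$. Let
\[
\zeta=M^{-3\alpha}\quad,\quad R=\lceil\zeta^{-4r-1}\rceil\quad,
\]
so that $R^{20r}\le M$. We call a tuple of integers {\em small\/} if its entries lie in $[-R,R]$. For $0<j<r$, let $\cP_j$ be the set of primes in $[E_j^*,(1+\zeta)E_j^*]$. By Huxley's theorem,
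\begin{equation}\label{eq:primes}
|\cP_j|\ge\frac{\zeta E_j^*}{2\log E_j^*}\ge M^{1/2}\quad.
\end{equation}
We will use repeatedly that a nonzero integer of size $M^{O(1)}$ has $O(\log M)$ prime factors.

For $j=1,\dots,r$ we construct a $j\times j$ integer matrix $A_j$ and rows $x_0,\dots,x_j\in\Zbb^j$, each stage extending the previous one. Let $E_j=\det A_j$ and $E_0=1$. Let $f^{(j)}$ be the upper unitriangular matrix for which $g^{(j)}:=A_jf^{(j)}$ is lower triangular. We require:
\begin{itemize}
\item[(a)] The entries of $f^{(j)}$, $g^{(j)}$, and $v_i:=x_if^{(j)}$ satisfy~\eqref{eq:approx}, and $E_{i-1}v_{ii}=d_i$ for $1\le i\le j$.
\end{itemize}
For $j=r$ we also require $E_r=d_{r+1}$; the proposition then follows, with $f=f^{(r)}$ and $g=g^{(r)}$. For $j<r$ we require instead three conditions that allow the induction to continue:
\begin{itemize}
\item[(b)] $E_j\in\cP_j$, and $E_j$ does not divide $d_1\cdots d_{r+1}$.
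\item[(c)] If $(k,k_0,\dots,k_j)\in\Zbb^j\times\Zbb^{j+1}$ is small and nonzero, then the row $k+\sum k_ix_i$ is not in $\Zbb^jA_j$.
\item[(d)] If $(k,k')\in\Zbb^j\times\Zbb^j$ is small and nonzero, then the column $d_{r+1}k+d_rk'$ is not in $A_j\Zbb^j$.
\end{itemize}
Note that $d_{r+1}k+d_rk'\ne0$ for small nonzero $(k,k')$, because $d_r>Rd_{r+1}$.

For $j=1$, let $x_1=d_1$. Choose an integer $x_0$ within $M^{-\alpha}g^*_{11}$ of $v^*_{01}$ such that $k+k_0x_0+k_1x_1\ne0$ for all small nonzero $(k,k_0,k_1)$. This is possible: since $d_1>R$, only $O(R^3)$ of the at least $M^{1-\alpha}$ candidates are excluded. Conditions (b), (c), (d) now ask that $E_1$ divide none of $O(R^3)$ nonzero integers of size $M^{O(1)}$. By~\eqref{eq:primes} there is such a prime in $\cP_1$, and we let $A_1=(E_1)$.

\subsection{}
Assume that stage $j<r$ has been constructed, and write $A=A_j$, $E=E_j$, $d=d_{j+1}$. The groups $\Zbb^j/\Zbb^jA$ (rows) and $\Zbb^j/A\Zbb^j$ (columns) have prime order $E$, and
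\[
\langle x,y\rangle:=x\adj(A)\,y\mod E
\]
is a perfect pairing between them. Fix $x^\circ$, $y^\circ$ with $\langle x^\circ,y^\circ\rangle=1$.

We first select a set $\cP'$ of candidates $E'$ for the next determinant. Each will satisfy
\begin{equation}\label{eq:admissible}
E\nmid E'\quad,\quad\text{and}\quad\langle x^\circ,E'k+dk'\rangle\ne0\quad\text{for all small nonzero $(k,k')$}\quad.
\end{equation}
If $j+1=r$, take $\cP'=\{d_{r+1}\}$; then~\eqref{eq:admissible} holds by (b) and (d). If $j+1<r$, let $\cP'$ consist of the primes in $\cP_{j+1}$ that satisfy~\eqref{eq:admissible} and do not divide $d_1\cdots d_{r+1}$. By (d) we have $\langle x^\circ,k\rangle\ne0$ for small $k\ne0$, and $E\nmid d$ by (b). So~\eqref{eq:admissible} excludes only $O(R^{2r})$ residue classes mod $E$. Each class contains at most $\zeta E^*_{j+1}/E+1$ elements of $\cP_{j+1}$, and $E\ge M$. By~\eqref{eq:primes}, in this case
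\begin{equation}\label{eq:many}
|\cP'|\ge\tfrac12|\cP_{j+1}|\ge\tfrac12M^{1/2}\quad.
\end{equation}

\subsection{}
Let $\beta$ be the column $(f^*_{k,j+1})_{k\le j}$, and define rows $\beta'$, $\beta''\in\Rbb^j$ by
\[
\beta'g^{(j)}=(g^*_{j+1,k})_{k\le j}\quad,\quad\beta''g^{(j)}=(v^*_{j+1,k})_{k\le j}\quad.
\]
Their entries have size $M^{O(1)}$. Given $E'\in\cP'$ and a nonzero residue $s$ mod $E$, there are a unique integer column $y$, unique integer rows $x$, $x'$, and unique integers $z_0,\dots,z_j$ such that
\begin{equation}\label{eq:choices}
\begin{aligned}
y&\equiv s\,y^\circ\mod A\Zbb^j\quad,& -A^{-1}y-\beta&\in[0,1)^j\quad,\\
x&\equiv-E'\bar s\,x^\circ\mod\Zbb^jA\quad,& xA^{-1}-\beta'&\in[0,1)^j\quad,\\
x'&\equiv-d\,\bar s\,x^\circ\mod\Zbb^jA\quad,& x'A^{-1}-\beta''&\in[0,1)^j\quad,\\
&&z_i-x_iA^{-1}y-v^*_{i,j+1}&\in[0,1)\quad.
\end{aligned}
\end{equation}
Since $\langle x,y\rangle=-E'$ and $\langle x',y\rangle=-d$, there are integers $z$, $z'$ with
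\[
Ez-x\adj(A)\,y=E'\quad,\quad Ez'-x'\adj(A)\,y=d\quad.
\]
We extend $x_i$ to $(x_i,z_i)$ for $i\le j$, and set
\[
x_{j+1}=(x',z')\quad,\quad A_{j+1}=\begin{pmatrix}A&y\\x&z\end{pmatrix}\quad.
\]
Then $\det A_{j+1}=E'$, and
\[
f^{(j+1)}=\begin{pmatrix}f^{(j)}&-A^{-1}y\\0&1\end{pmatrix}\quad,\quad
g^{(j+1)}=\begin{pmatrix}g^{(j)}&0\\xA^{-1}g^{(j)}&E'/E\end{pmatrix}\quad.
\]
Further, $v_{j+1}=(x'A^{-1}g^{(j)},\,d/E)$, and for $i\le j$ the vector $v_i$ acquires the entry $z_i-x_iA^{-1}y$.

The quantities on the right in~\eqref{eq:choices} form a point $\omega(s)\in[0,1)^{4j+1}$. Call $(E',s)$ {\em good\/} if $\omega(s)\in[0,\zeta)^{4j+1}$. For a good pair, (a) holds at stage $j+1$. Indeed, the $k$-th entries of $xA^{-1}g^{(j)}$ and $x'A^{-1}g^{(j)}$ differ from their targets by at most
\[
\zeta\sum_l|g^{(j)}_{lk}|\le\zeta\,r(M^\alpha+1)\,g^*_{kk}\le M^{-\alpha}g^*_{kk}\quad;
\]
the entries $E'/E$ and $d/E$ equal their targets up to a factor $1+O(\zeta)$; and the other new entries are within $\zeta$ of their targets.

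\begin{lemma}\label{good}
For each $E'\in\cP'$, there are at least $E/R$ values of $s$ for which $(E',s)$ is good.
\end{lemma}

\begin{proof}
Pair $\omega(s)$ with a small nonzero frequency $(k,k',k'',k_0,\dots,k_j)\in\Zbb^{4j+1}$. Modulo $1$, and up to a constant independent of $s$, the result is
\[
-\frac1E\Big(s\,\big\langle k+\textstyle\sum k_ix_i,\,y^\circ\big\rangle+\bar s\,\big\langle x^\circ,\,E'k'+dk''\big\rangle\Big)\quad.
\]
By (c) and~\eqref{eq:admissible}, the coefficients of $s$ and $\bar s$ are not both zero. Since $4j+1\le4r$, Weil's bound and the Erd\H os--Tur\'an--Koksma inequality show that the proportion of good $s$ is at least
\[
\zeta^{4r}-O(R^{-1}+R^{4r}E^{-1/2})\ge\frac{\zeta^{-1}-O(1)}R\ge\frac2R\quad.\qedhere
\]
\end{proof}

If $j+1=r$, any good pair completes the construction.

\subsection{}
Let $j+1<r$. Condition (b) holds by the choice of $\cP'$. We count the pairs $(E',s)$ for which (c) or (d) fails at stage $j+1$.

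For a row $a=(a',a'')\in\Zbb^j\times\Zbb$, let $\Phi(a)=Ea''-a'\adj(A)\,y$. This is the determinant of $A_{j+1}$ with its last row replaced by $a$, so $E'$ divides $\Phi(a)$ if $a\in\Zbb^{j+1}A_{j+1}$. Fix a small nonzero tuple as in (c), with $k=(k',k'')$, and let $a=k+\sum_{i\le j+1}k_ix_i$. Since $\Phi(x_{j+1})=d$, and $y$ and the $z_i$ are determined by $s$, {\em the integer $\Phi(a)$ depends on $s$ but not on $E'$.} It has size $M^{O(1)}$. In terms of the rows of stage $j$,
\[
\Phi(a)\equiv-s\,\big\langle k'+\textstyle\sum_{i\le j}k_ix_i,\,y^\circ\big\rangle+k_{j+1}d\mod E\quad.
\]
If $(k',k_0,\dots,k_j)\ne0$, then by (c) at stage $j$ this vanishes for at most one $s$. Otherwise $\Phi(a)=Ek''+k_{j+1}d$, which is nonzero since $E\nmid d$ and $E>R$. In either case, $E'$ divides $\Phi(a)$ for at most $|\cP'|+O(E\log M)$ pairs $(E',s)$.

Similarly, for a column $b=(b',b'')$ let $\Psi(b)=Eb''-x\adj(A)\,b'$, which is divisible by $E'$ if $b\in A_{j+1}\Zbb^{j+1}$. Fix $b=d_{r+1}k+d_rk'$ as in (d). For each $E'$, the map $s\mapsto t=-E'\bar s$ permutes the nonzero residues mod $E$, so we may count pairs $(E',t)$ instead. The row $x$ depends only on $t$, and hence so does $\Psi(b)$, an integer of size $M^{O(1)}$. If $b'\ne0$, then $\Psi(b)\equiv-t\langle x^\circ,b'\rangle\not\equiv0$ mod $E$, by (d) at stage $j$. If $b'=0$, then $\Psi(b)=Eb''\ne0$. Thus $E'$ divides $\Psi(b)$ for $O(E\log M)$ pairs.

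There are $O(R^{2r+1})$ small tuples to consider. Therefore (c) and (d) hold for all but
\[
O\big(R^{2r+1}(|\cP'|+E\log M)\big)
\]
pairs. By Lemma~\ref{good} there are at least $|\cP'|E/R$ good pairs. This is the larger number, by~\eqref{eq:many} and since $E\ge M\ge R^{20r}$. So some good pair satisfies (c) and (d). This completes the induction, and the proof of Proposition~\ref{arith}.

%%%

\section{Proof of Theorem~\ref{main}}\label{pf2}

\subsection{}
We will prove the theorem for every $n\ge3$, with $\eta=1/(20000\,n^4)$, under the additional assumption
\begin{equation}\label{eq:extra}
d_n\le d_{n-1}^{2/3}\quad.
\end{equation}
This includes the case $d_n=1$.

The remaining case then follows, with $\eta=10^{-5}n^{-4}$. Indeed, if~\eqref{eq:extra} fails, then $\min(d_1,d_n)\ge m^{2/3}$ and $d_n^2/d_{n-1}\ge m^{1/3}$. Since $10^{-5}n^{-4}\le\frac23\cdot\frac1{20000(n+1)^4}$, for large $m$ there is a Cremona transformation of $\Pbb^{n+1}$ with multidegrees $(1,d_1,\dots,d_n,1)$. Restricting it to a general hyperplane, and then projecting from a point outside the closure of the image, gives a map $\Pbb^n\dashrightarrow\Pbb^n$ with multidegrees $(1,d_1,\dots,d_n)$.

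From now on we assume~\eqref{eq:extra}. Implied constants depend only on $n$, and $m$ is large in terms of $n$. We let $r=n-1$, and introduce the small parameters
\[
\delta=\frac{m^{-\eta}}{20n}\quad,\quad\lambda=\delta^2\quad,\quad\kappa=\delta^6\quad,\quad\eps=\kappa^{r+2}\quad.
\]

\subsection{}
By log-concavity, $m\le d_j\le m^n$ for $0<j<n$. Define $\theta$ by
\[
d_1^{1-\theta}=(d_{n-1}/d_n)^\theta\quad.
\]
Both $d_1$ and $d_{n-1}/d_n$ lie between $m^{1/3}$ and $m^n$, so $\theta$ and $1-\theta$ are at least $1/4n$. One of these two numbers is at most $m$, so $d_1^{1-\theta}\le m^{1-1/4n}$. We interlace the ratios $\rho_i=d_i/d_{i-1}$ by setting, for $1\le i\le r$,
\[
\sigma_i=\rho_i^\theta\rho_{i+1}^{1-\theta}\quad,\quad e_i=\sigma_1\cdots\sigma_i\quad,\quad t_i=\frac{d_i}{e_{i-1}}\quad,\quad t_i'=\frac{t_i}{\sigma_i}\quad,
\]
with $e_0=1$.

\begin{lemma}\label{numbers}
We have $e_r=d_n$, and $e_j\ge m^{1/4n}$ for $0<j<r$. Further,
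\[
t_{i+1}\le(1-\delta)t_i\quad,\quad t'_i\le(1-\delta)t'_{i+1}\quad,\quad\sigma_{i+1}\le(1-\delta)\sigma_i
\]
for $i<r$, and $1+\sigma_i\le(1-\delta)t_i$ for all $i$.
\end{lemma}

\begin{proof}
The first two assertions follow from $e_j=d_j^\theta d_{j+1}^{1-\theta}/d_1^{1-\theta}$. Let $G_j=\rho_j/\rho_{j+1}$. The definitions, together with $e_r=d_n$, give
\[
t_i=\prod_{j=i}^rG_j^\theta\quad,\quad t_i'=\prod_{j=1}^iG_j^{1-\theta}\quad.
\]
By~\eqref{eq:margin}, each factor is at least $(1+m^{-\eta})^{1/4n}\ge(1-2\delta)^{-1}$. This proves the displayed inequalities, and shows that $1/t_i$ and $1/t_i'$ are at most $1-2\delta$. Also $t_it_i'\ge(\rho_1/\rho_n)^{1/4n}\ge m^{1/4n}$, so one of $1/t_i$, $1/t'_i$ is at most $m^{-1/8n}\le\delta$. Hence $(1+\sigma_i)/t_i=1/t_i+1/t_i'\le1-\delta$.
\end{proof}

\subsection{}
Let $b_1,\dots,b_r$ be a basis of a real vector space $V$. For $x=\sum x_kb_k$, and for $\nu$ equal to one of the sequences $1=(1,\dots,1)$, $\sigma$, $t$, let $|x|_\nu=\max_k|x_k|/\nu_k$. In each case $\nu_k$ is nonincreasing and $\nu_k/\sigma_k$ is nondecreasing. Consider the linear forms
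\[
\xi_i(x)=\sum_k\min(1,\sigma_i/\sigma_k)\,x_k\quad,\qquad i=1,\dots,r\quad.
\]

\begin{lemma}\label{norms}
For $\nu=1,\sigma,t$ and $x\in V$, we have $\frac\delta4\,|x|_\nu\le\max_i|\xi_i(x)|/\nu_i\le r\,|x|_\nu$.
\end{lemma}

\begin{proof}
The monotonicity properties of $\nu$ give $\xi_i(\nu_kb_k)\le\nu_i$, and the upper bound follows. With $\xi_{r+1}=0$ and $\sigma_{r+1}=0$ we have $\xi_i-\xi_{i+1}=(\sigma_i-\sigma_{i+1})\sum_{k\le i}x_k/\sigma_k$. Therefore
\[
x_k=\frac{\xi_k-\xi_{k+1}}{1-\sigma_{k+1}/\sigma_k}-\frac{\sigma_k}{\sigma_{k-1}}\cdot\frac{\xi_{k-1}-\xi_k}{1-\sigma_k/\sigma_{k-1}}\quad,
\]
without the second term if $k=1$. This gives the lower bound.
\end{proof}

The real solution to our problem consists of the following vectors:
\begin{align*}
p_j^*&=\frac{b_j-\kappa b_{j+1}}{1-\kappa}\quad(j<r)\quad,&p_r^*&=b_r\quad,\\
q_j^*&=\frac{\sigma_jb_j-\kappa\sigma_{j-1}b_{j-1}}{1-\kappa}\quad(j>1)\quad,&q_1^*&=\sigma_1b_1\quad,\\
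w_i^*&=\big(t_i+\xi_i(w_0^*)\big)\,b_i\quad(1\le i\le r)\quad,&w_0^*&=-\lambda\sum_kt_kb_k\quad.
\end{align*}
The terms in $\kappa$ will keep the facets of $P+Q$ under control when these vectors are perturbed. By Lemma~\ref{norms}, $w_i^*=(1+O(\lambda))\,t_ib_i$ for $i\ge1$. A direct computation gives
\begin{equation}\label{eq:values}
\begin{aligned}
\xi_i(p_j^*)&=1\quad(j\ge i)\quad,\qquad&\xi_i(p_j^*)&\le\tfrac{1-\delta}{1-\kappa}\quad(j<i)\quad,\\
\xi_i(q_j^*)&=\sigma_i\quad(j\le i)\quad,&\xi_i(q_j^*)&\le\tfrac{1-\delta}{1-\kappa}\,\sigma_i\quad(j>i)\quad.
\end{aligned}
\end{equation}

\subsection{}\label{apply}
We now move these vectors into a lattice. With $p_0^*=q^*_{r+1}=0$, let
\[
f_j^*=p_j^*-p^*_{j-1}\quad,\quad g_j^*=q_j^*-q^*_{j+1}\quad,\quad v_0^*=w_0^*\quad,\quad v_j^*=w_j^*-w_0^*
\]
for $1\le j\le r$. By~\eqref{eq:values}, $\xi_k(f_j^*)=0$ for $k<j$ and $\xi_k(g_j^*)=0$ for $k>j$. The diagonal values are
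\[
\xi_j(f_j^*)=a_j\quad,\quad\xi_j(g_j^*)=\sigma_ja_{j+1}\quad,\quad\xi_j(v_j^*)=t_j\quad,
\]
where $a_1=a_{r+1}=1$, and $a_j=(1-\sigma_j/\sigma_{j-1})/(1-\kappa)$ for $2\le j\le r$. Note that $\delta\le a_j\le2$.

Identify $V$ with $\Rbb^r$ by means of the coordinates $\xi_k/a_k$, and view the $f_j^*$, $g_j^*$ as the rows of matrices $f^*$, $g^*$. We check the hypotheses of Proposition~\ref{arith}, with $M=m^{1/5n}$ and $C=5n(n+1)$. By the choice of $\eta$,
\begin{equation}\label{eq:precision}
M^{-\alpha}\le\delta^{6r+14}=\delta^2\eps\quad.
\end{equation}
All entries are $O(m^n/\delta)$. The matrices have the required shapes, and $|g^*_{jk}|=O(\delta^{-1})\,g^*_{kk}$ by Lemma~\ref{norms}. We have $E_j^*=e_ja_{j+1}$. Hence $E_j^*\ge\delta m^{1/4n}\ge M$ for $0<j<r$, $E_r^*=d_n$, and $E^*_{i-1}v^*_{ii}=e_{i-1}t_i=d_i$. Finally $d_1\ge M$, and $d_{n-1}/d_n\ge m^{1/3}\ge M$.

Let $f_j$, $g_j$, $v_i$ be the vectors given by the proposition, and let $\Lambda$ be the lattice spanned by the $f_j$. Define
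\[
p_j=f_1+\cdots+f_j\quad,\quad q_j=g_j+\cdots+g_r\quad,\quad w_0=v_0\quad,\quad w_j=v_0+v_j\quad.
\]
The $p_j$ are a basis of $\Lambda$, and the $q_j$, $w_i$ belong to $\Lambda$. Since $f$ and $g$ are triangular and $\det f=1$, \eqref{eq:exact} computes the following determinants with respect to $\Lambda$:
\begin{equation}\label{eq:dets}
\det(q_1,\dots,q_r)=d_n\quad,\quad\det(g_1,\dots,g_{i-1},w_i-w_0,f_{i+1},\dots,f_r)=d_i\quad.
\end{equation}
By~\eqref{eq:approx}, the values of $\xi_k$ on $f_j-f_j^*$, $g_j-g_j^*$, $v_i-v_i^*$ are $O(M^{-\alpha})$ times $1$, $\sigma_k$, $t_k$, respectively. Lemma~\ref{norms} and~\eqref{eq:precision} then give
\begin{equation}\label{eq:close}
|p_j-p_j^*|_1\le\eps\quad,\quad|q_j-q_j^*|_\sigma\le\eps\quad,\quad|w_i-w_i^*|_t\le\eps\quad.
\end{equation}

Let
\[
P=\conv(0,p_1,\dots,p_r)\quad,\quad Q=\conv(0,q_1,\dots,q_r)\quad,
\]
and let $N$ be the convex hull of $P+Q$ and $w_0,\dots,w_r$. If we identify $\Lambda$ with $\Zbb^r$ using the basis $p_j$, these are the polytopes attached to the map~\eqref{eq:map} with $F=x^{w_0}+\cdots+x^{w_r}$. This map is defined over the prime field, and has $\gamma_n=d_n$. By Theorem~\ref{formula}, it remains to prove that
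\begin{equation}\label{eq:goal}
\MV(N,P[r-i],Q[i-1])=d_i\qquad\text{for $1\le i\le r$}\quad.
\end{equation}

\subsection{}
For a linear form $u$ on $V$, let $K^u$ be the face of a polytope $K$ on which $u$ is maximal. Write $u_k=u(b_k)$ and $\|u\|=\max_kt_k|u_k|$.

Since $f$ and $g$ are triangular, $\xi_i$ is constant on $p_i,\dots,p_r$ and on $q_1,\dots,q_i$. By~\eqref{eq:values} and~\eqref{eq:close}, it follows that
\begin{equation}\label{eq:faces}
P^{\xi_i}=\conv(p_i,\dots,p_r)\quad,\quad Q^{\xi_i}=\conv(q_1,\dots,q_i)\quad.
\end{equation}
The edges $f_{i+1},\dots,f_r$ and $g_1,\dots,g_{i-1}$ of these faces are independent by~\eqref{eq:dets}. So $\xi_i$ is an outer normal of a facet of $P+Q$. We will show that all other facet normals lie close to the negative orthant.

\begin{lemma}\label{facets}
Let $u$ be an outer normal of a facet of $P+Q$. Then either $u$ is a positive multiple of some $\xi_i$, or
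\begin{equation}\label{eq:negative}
t_ku_k\le\lambda^2\|u\|\qquad\text{for all $k$}\quad.
\end{equation}
\end{lemma}

\begin{proof}
Assume that $t_\ell u_\ell>\lambda^2\|u\|$ for some $\ell$. Then $u_\ell>0$. As $t_k$ decreases and $t'_k$ increases,
\begin{equation}\label{eq:sides}
|u_k|\le\lambda^{-2}u_\ell\quad(k\le\ell)\quad,\qquad\sigma_k|u_k|\le\lambda^{-2}\sigma_\ell u_\ell\quad(k\ge\ell)\quad.
\end{equation}
Let $c=\max_Pu\ge0$ and $c'=\max_Qu\ge0$. We will twice use the symmetry that exchanges $P$ and $Q$: it reverses the order of the indices and replaces $b_k$, $\sigma_k$, $t_k$ by $\sigma_kb_k$, $1/\sigma_k$, $t_k'$.

We first show that the perturbation~\eqref{eq:close} is negligible compared with $c$. Let $U=\max_k|u_k|$ and $\bar c=c+r\eps U$, so that $u(p_j^*)\le\bar c$ for all $j$. That is,
\[
u_r\le\bar c\quad,\qquad u_j\le(1-\kappa)\bar c+\kappa u_{j+1}\quad(j<r)\quad.
\]
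By descending induction, $u_j\le\bar c$ for all $j$. The same inequalities give $u_{j+1}\ge(u_j-\bar c)/\kappa$; starting from $u_\ell>0$, we get $u_j\ge-r\kappa^{-r}\bar c$ for $j\ge\ell$. Together with~\eqref{eq:sides}, this yields $U\le r\kappa^{-r}(c+r\eps U)$. Since $\eps=\kappa^{r+2}$, we conclude that $U\le2r\kappa^{-r}c$. Thus $c>0$ and $r\eps U\le\kappa c$. The symmetric argument applies to $c'$ and $\max_k\sigma_k|u_k|$.

Let $I=\{j\,|\,p_j\in P^u\}$ and $J=\{j\,|\,q_j\in Q^u\}$. With the convention that terms with indices out of range are $0$, we have shown that
\begin{gather}
u_j\le(1+\kappa)c\quad,\quad\sigma_ju_j\le(1+\kappa)c'\qquad\text{for all $j$}\quad,\label{eq:A}\\
u_j\ge(1-2\kappa)c+\kappa u_{j+1}\qquad\text{for $j\in I$}\quad,\label{eq:B}\\
\sigma_ju_j\ge(1-2\kappa)c'+\kappa\sigma_{j-1}u_{j-1}\qquad\text{for $j\in J$}\quad.\label{eq:C}
\end{gather}
As $c,c'>0$, neither $P^u$ nor $Q^u$ contains $0$. Their sum has dimension $r-1$, so
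\begin{equation}\label{eq:count}
|I|+|J|\ge r+1\quad.
\end{equation}

Let $j\in I$, $j<\ell$. By~\eqref{eq:sides} and~\eqref{eq:A} we have $\kappa|u_{j+1}|\le2\delta^2c$, so~\eqref{eq:B} gives $u_j\ge(1-O(\delta^2))c$. Comparing with~\eqref{eq:A}, and arguing in the same way with~\eqref{eq:C}, we obtain
\begin{equation}\label{eq:D}
\begin{aligned}
\sigma_jc&\le(1+O(\delta^2))\,c'&&\text{for $j\in I$, $j<\ell$}\quad,\\
c'&\le(1+O(\delta^2))\,\sigma_kc\qquad&&\text{for $k\in J$, $k>\ell$}\quad.
\end{aligned}
\end{equation}
Since $\sigma_k\le(1-\delta)\sigma_j$ for $j<k$, such indices $j$ and $k$ cannot both exist. By symmetry we may assume that $i:=\min I\ge\ell$. By~\eqref{eq:count} we have $|J|\ge i$, so $k:=\max J\ge i$.

Suppose that $k>i$. By~\eqref{eq:A} and the second line of~\eqref{eq:D},
\[
u_i\le(1+O(\delta^2))\,\frac{\sigma_k}{\sigma_i}\,c\le\Big(1-\frac\delta2\Big)c\quad.
\]
Now~\eqref{eq:B} gives $\kappa u_{i+1}\le-\delta c/3$. Using~\eqref{eq:D} again,
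\[
\sigma_{i+1}|u_{i+1}|\ge\frac{\delta\,\sigma_kc}{3\kappa}\ge\frac{\delta^{-5}c'}4\quad.
\]
But $i+1>\ell$, so~\eqref{eq:sides} and~\eqref{eq:A} give $\sigma_{i+1}|u_{i+1}|\le2\delta^{-4}c'$. This is a contradiction.

Therefore $k=i$, and~\eqref{eq:count} forces $I=\{i,\dots,r\}$ and $J=\{1,\dots,i\}$. By~\eqref{eq:faces}, $u$ and $\xi_i$ are outer normals of the same facet.
\end{proof}

\begin{lemma}\label{vertices}
The maximum of $\xi_i$ on $N$ is attained at $w_i$. If $u\ne0$ satisfies~\eqref{eq:negative}, then its maximum on $N$ is attained at $w_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{numbers}, $\xi_i(t_kb_k)\le(1-\delta)t_i$ for $k\ne i$. By~\eqref{eq:close} and Lemma~\ref{norms}, we get
\[
\xi_i(w_i)=(1+O(\lambda))t_i\quad,\qquad\xi_i(w_k)\le(1-\delta+O(\lambda))t_i\quad(0\le k\le r,\ k\ne i)\quad.
\]
The maximum of $\xi_i$ on $P+Q$ is $(1+O(\eps))(1+\sigma_i)\le(1-\delta+O(\eps))t_i$. Since $\lambda=\delta^2$, the first assertion follows.

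If $u$ satisfies~\eqref{eq:negative}, then $t_ku_k=-\|u\|$ for some $k$, and hence $u(w_0)\ge\frac\lambda2\|u\|$. On the other hand $u(w_j)$, $u(p_j)$, $u(q_j)$ are bounded above by $O(\lambda^2)\|u\|$ for $1\le j\le r$. This follows from~\eqref{eq:negative} and~\eqref{eq:close}, since $t_k\ge\max(1,\sigma_k)$ and $\eps\le\kappa\le\lambda^2$. The second assertion follows.
\end{proof}

\subsection{}
For any polytope $K$ we have (\cite{Schneider}, \S5.1, in the lattice normalization)
\[
\MV(K,P[r-i],Q[i-1])=\sum_uS_i(u)\,\max_Ku\quad.
\]
Here $u$ ranges over the primitive outer facet normals of $P+Q$, and $S_i(u)$ is the $(r-1)$-dimensional mixed volume $\MV(P^u[r-i],Q^u[i-1])$ with respect to the lattice $\Lambda\cap\ker u$. Taking $K=\{w_0\}$ shows that $\sum_uS_i(u)\,u(w_0)=0$. Let $\bar\xi_k$ be the primitive positive multiple of $\xi_k$. By Lemmas~\ref{facets} and~\ref{vertices},
\[
\MV(N,P[r-i],Q[i-1])=\sum_{k=1}^rS_i(\bar\xi_k)\,\bar\xi_k(w_k-w_0)\quad.
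\]
By~\eqref{eq:faces}, $P^{\xi_k}$ and $Q^{\xi_k}$ are simplices of dimensions $r-k$ and $k-1$. Hence $S_i(\bar\xi_k)=0$ for $k\ne i$, while $S_i(\bar\xi_i)$ is the index in $\Lambda\cap\ker\xi_i$ of the lattice spanned by $g_1,\dots,g_{i-1},f_{i+1},\dots,f_r$. So the sum equals
\[
|\det(g_1,\dots,g_{i-1},w_i-w_0,f_{i+1},\dots,f_r)|\quad,
\]
which is $d_i$ by~\eqref{eq:dets}. This proves~\eqref{eq:goal}, and Theorem~\ref{main} follows.

%%%

\section{The boundary layer}\label{boundary}

\subsection{}
We first check that few sequences are left out by Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{density}]
For (ii), note that $m\to\infty$ with $k$, while the quotients $d_i^2/(d_{i-1}d_{i+1})$ are constants larger than $1$ or tend to infinity.

For (i), let $T=d^2d^3\cdots d^{n-1}$. A log-concave sequence with $d_1=d$ has $d_i\le d^i$. Choosing $d_2,\dots,d_{n-1}$ successively so that $4^{-i}d\le d_i/d_{i-1}\le2\cdot4^{-i}d$, we see that for large $d$ the number of log-concave sequences is at least a constant times $T$.

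Those with $d_{n-1}\le2d^{n-2}$ number $O(T/d)$. For the others, $m=d$ and~\eqref{eq:margin} holds for $i=n-1$. If~\eqref{eq:margin} fails for some $i\le n-2$, then $d_{i+1}$ lies between $y/(1+d^{-\eta})$ and $y$, where $y=d_i^2/d_{i-1}\le d^{i+1}$. Given the previous terms, this leaves $O(d^{i+1-\eta})$ values for $d_{i+1}$. So Theorem~\ref{main} applies to all but $O(Td^{-\eta})$ sequences.
\end{proof}

\subsection{}
Finally we show that some of these sequences do not occur.

\begin{proof}[Proof of Proposition~\ref{obstruction}]
Restricting to a general $\Pbb^3$, we obtain a map $\Pbb^3\dashrightarrow\Pbb^n$ with multidegrees $\gamma_0,\dots,\gamma_3$, defined by forms of degree $a$ without common factor. The number $a^2-\gamma_2=1$ is the sum of the multiplicities of the base ideal at the base points on a general plane. Thus a general plane contains exactly one base point, and hence the base locus contains a line.

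Let $D$ be the exceptional divisor of the blow-up of this line. The class $L=ah-D$ is nef, and $L^3=a^3-3a+2$. On a birational model dominating both this blow-up and the graph, $L-H$ is effective. Therefore
\[
L^3-\gamma_3=(L-H)\cdot(L^2+L\cdot H+H^2)\ge0\quad,
\]
which is the stated inequality.

Now let $n\ge4$, and consider the sequence given by $d_0=d_n=1$,
\[
d_1=a\quad,\quad d_2=a^2-1\quad,\quad d_3=a^3-3a+3\quad,
\]
and $d_i=(n+1-i)\,d_{i-1}$ for $4\le i\le n-1$. For large $a$ it has $m=a$ and satisfies $d_i^2\ge(1+\frac1{2a^2})\,d_{i-1}d_{i+1}$ for $0<i<n$. In particular, for any fixed $\eta>2$ it satisfies~\eqref{eq:margin} once $a$ is large enough. By the inequality just proved, it is not the sequence of multidegrees of a rational map.
\end{proof}

%%%

\begin{thebibliography}{99}

\bibitem{Aluffi} P.~Aluffi, {\em Multidegrees of monomial rational maps}, arXiv:1308.4152.

\bibitem{Dolgachev} I.~V.~Dolgachev, {\em Classical algebraic geometry: a modern view}, Cambridge University Press, 2012.

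\bibitem{DT} M.~Drmota and R.~F.~Tichy, {\em Sequences, discrepancies and applications}, Lecture Notes in Math.~1651, Springer, 1997.

\bibitem{Fulton} W.~Fulton, {\em Introduction to toric varieties}, Princeton University Press, 1993.

\bibitem{GSP} G.~Gonzalez-Sprinberg and I.~Pan, {\em On characteristic classes of determinantal Cremona transformations}, Math. Ann. 335 (2006), 479--487.

\bibitem{GM} G.~Grassi and A.~Massarenti, {\em Quadratic Cremona transformations of $\Pbb^4$}, arXiv:2608.18646.

\bibitem{Huh1} J.~Huh, {\em Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs}, J. Amer. Math. Soc. 25 (2012), 907--927.

\bibitem{Huh2} J.~Huh, {\em Correspondences between projective planes}, arXiv:1303.4113.

\bibitem{Huxley} M.~N.~Huxley, {\em On the difference between consecutive primes}, Invent. Math. 15 (1972), 164--170.

\bibitem{Johnson} P.~M.~Johnson, {\em Inverses of monomial Cremona transformations}, arXiv:1105.1188.

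\bibitem{Laz} R.~Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Pan1} I.~Pan, {\em Les transformations de Cremona stellaires}, Proc. Amer. Math. Soc. 129 (2001), 1257--1262.

\bibitem{Pan2} I.~Pan, {\em On Cremona transformations of $\Pbb^3$ with all possible bidegrees}, arXiv:1304.2038.

\bibitem{Schneider} R.~Schneider, {\em Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{Shephard} G.~C.~Shephard, {\em Inequalities between mixed volumes of convex sets}, Mathematika 7 (1960), 125--138.

\bibitem{Weil} A.~Weil, {\em On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 204--207.

\end{thebibliography}

\end{document}
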